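\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Conjugate varieties of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety. Applying an automorphism of $\C$ to the equations of $X$ gives a variety which is said to be \emph{conjugate} to $X$. We construct conjugate surfaces, and conjugate simply connected threefolds, whose real cohomology rings are not isomorphic. In addition, we show that every birational class of dimension at least four contains such a pair. None of the three dimensions can be lowered.
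\end{abstract}
\maketitle

\section{Introduction}

In this paper, a \emph{variety} is a connected smooth complex projective variety unless stated otherwise, and $H^\ast(X)$ is its cohomology ring with real coefficients. For $\sigma\in\Aut(\C)$, the \emph{conjugate variety} $X^\sigma$ is obtained by applying $\sigma$ to the coefficients of the equations of $X$. For example, a projective toric variety is defined over $\Q$, so it is isomorphic to all of its conjugates.

Conjugate varieties have the same Betti numbers and the same $\ell$-adic cohomology rings. Nevertheless, Serre \cite{Serre} showed that their fundamental groups may differ, and this already happens for surfaces (see, for example, \cite{BCG}). Grothendieck asked whether the cohomology rings may differ, and Reed \cite{Reed} asked whether simply connected conjugate varieties can fail to be homeomorphic.

Charles \cite{Charles} answered the first question with $12$-dimensional varieties whose real cohomology rings are not isomorphic. Schreieder \cite{Sch} answered the second with simply connected examples of this kind in every dimension at least $4$. He also found such examples in every birational class of dimension at least $10$. To our knowledge, these are the best bounds so far. In particular, they leave Reed's question open in dimension three, the first dimension in which the answer is not forced by the classification of $4$-manifolds.

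\begin{problem}\label{prob}
In which dimensions can conjugation change the real cohomology ring of a variety, of a simply connected variety, or of some member of each birational class?
\end{problem}

We solve all three parts of this problem. Our first two results concern surfaces and threefolds.

\begin{theorem}\label{main1}
There are conjugate surfaces $S$ and $S^\sigma$ such that $H^\ast(S)\not\cong H^\ast(S^\sigma)$ as graded rings.
\end{theorem}

\begin{theorem}\label{main2}
There are conjugate simply connected threefolds $X$ and $X^\sigma$ such that $H^\ast(X)\not\cong H^\ast(X^\sigma)$ as graded rings. In particular, they are not homotopy equivalent.
\end{theorem}

From dimension four on, the birational type can be prescribed.

\begin{theorem}\label{main3}
Let $X$ be a variety of dimension at least $4$. Then there are conjugate varieties $Y$ and $Y^\sigma$, both birational to $X$, such that $H^\ast(Y)\not\cong H^\ast(Y^\sigma)$ as graded rings.
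\end{theorem}

\begin{corollary}\label{main4}
Pairs of conjugate $n$-dimensional varieties with non-isomorphic real cohomology rings exist
\begin{enumerate}
\item among all varieties if and only if $n\geq2$;
\item among simply connected varieties if and only if $n\geq3$;
\item in every birational class if and only if $n\geq4$.
\end{enumerate}
\end{corollary}

One step in the proof of Theorem~\ref{main2} draws on the work of Choi and Park \cite{CP} on projective bundles over toric surfaces. By examining which products of degree two classes vanish, they show that, outside a few small cases, a ring isomorphism must respect the base of the bundle. They then compare characteristic classes and apply the classification of $6$-manifolds by Wall and Jupp. We examine square-zero classes in a similar way in Proposition~\ref{prop:squarezero}. The proofs of Theorems~\ref{main2} and~\ref{main3} use exceptional divisors, which are projective bundles over the centers of blow-ups. The kernels of multiplication by degree two classes recover data from these centers, and we arrange that the data contain a sign which conjugation reverses. The Wall--Jupp classification shows that Theorem~\ref{main3} is sharp.

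Several other ingredients are borrowed. Recording Hodge-theoretic data by blow-ups is due to Voisin \cite{Voisin}, and it underlies both \cite{Charles} and \cite{Sch}. The use of two different imaginary quadratic fields comes from \cite{Charles}, and quotients of Kummer type are used to obtain simply connected examples in \cite{Voisin} and \cite{Sch}.

In Section~\ref{sec:sign}, we attach a sign to a linear map between the $(1,1)$-classes of two abelian surfaces. In Section~\ref{sec:surface}, we read this sign from the cohomology of a surface and prove Theorem~\ref{main1}. Section~\ref{sec:three}, which is independent of these two sections, contains the proof of Theorem~\ref{main2}. In Section~\ref{sec:blowup}, we prove Theorem~\ref{main3}, and in the last section we deduce Corollary~\ref{main4}.

\section{Orientations in the cohomology of abelian surfaces}\label{sec:sign}

Conjugation applies to subvarieties, line bundles and morphisms. It commutes with products and blow-ups, and it preserves ampleness and intersection numbers. If an endomorphism of an abelian variety has the eigenvalue $\lambda$ on the tangent space, then its conjugate has the eigenvalue $\sigma(\lambda)$.

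Let $A$ be an abelian surface with linear coordinates $z_1,z_2$. The space $N(A)\subset H^2(A)$ of real $(1,1)$-classes consists of the classes
$$\frac i2\sum_{j,k}h_{jk}\,dz_j\wedge d\bar z_k,$$
where $h=(h_{jk})$ is a Hermitian matrix. Let $N^+(A)$ be the cone of positive definite ones. We orient $N(A)$ by the coordinates
$$(h_{11},\,h_{22},\,\operatorname{Re}h_{12},\,\operatorname{Im}h_{12}).$$
This does not depend on $z_1,z_2$, because $GL_2(\C)$ is connected.

Let $A'$ be another abelian surface. A linear isomorphism $g\colon H^1(A)\to H^1(A')$ extends to a ring isomorphism, again denoted by $g$. Define $\det g$ by $\int_{A'}g(\xi)=\det g\int_A\xi$.

\begin{lemma}\label{lem:orientation}
Suppose that $g(N(A))=N(A')$. Then $\det g>0$. Moreover, there is $\epsilon=\pm1$ such that $g(N^+(A))=\epsilon N^+(A')$ and $g$ multiplies the orientation of $N(A)$ by $\epsilon$.
\end{lemma}

\begin{proof}
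The map $g$ respects the orthogonal complement $H^{2,0}\oplus H^{0,2}$ of $N\otimes\C$, and hence the pair of isotropic lines $H^{2,0}$, $H^{0,2}$. The line $H^{2,0}=\bigwedge^2H^{1,0}$ determines the plane $H^{1,0}$. Thus, in suitable coordinates on $A'$, either $g(dz_j)=dz'_j$ for $j=1,2$, or $g(dz_j)=d\bar z'_j$ for $j=1,2$. In both cases $\det g>0$. On Hermitian matrices, $g$ is the identity in the first case. In the second case it is $h\mapsto-\bar h$, which has determinant $-1$.
\end{proof}

\begin{definition}
Let $A_1,A_2$ be abelian surfaces. A linear isomorphism $\psi\colon N(A_1)\to N(A_2)$ is \emph{admissible} if $\psi(N^+(A_1))$ meets $N^+(A_2)$ and does not meet $-N^+(A_2)$. We put $\sgn\psi=1$ if $\psi$ preserves the orientations, and $\sgn\psi=-1$ otherwise.
\end{definition}

The inverse of an admissible map is admissible and has the same sign.

\begin{lemma}\label{lem:sign}
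Let $\psi\colon N(A_1)\to N(A_2)$ and $\psi'\colon N(A'_1)\to N(A'_2)$ be admissible. Let $g_r\colon H^1(A_r)\to H^1(A'_r)$, $r=1,2$, be isomorphisms with $g_r(N(A_r))=N(A'_r)$. If $\psi'g_1=\mu\,g_2\psi$ for some $\mu>0$, then $\sgn\psi=\sgn\psi'$.
\end{lemma}

\begin{proof}
Let $\epsilon_r$ be the sign of $g_r$ in Lemma~\ref{lem:orientation}. Choose $x\in N^+(A_1)$ with $\psi(x)\in N^+(A_2)$. Then $\psi'$ maps $\epsilon_1g_1(x)\in N^+(A'_1)$ into $\epsilon_1\epsilon_2N^+(A'_2)$. Hence $\epsilon_1\epsilon_2=1$, and $\sgn\psi'=\epsilon_1\epsilon_2\sgn\psi=\sgn\psi$.
\end{proof}

\begin{example}\label{ex:cm}
Let $d$ be a positive integer, let $E=\C/\Z[\sqrt{-d}]$, and let $A=E\times E$. Let $F_1,\ldots,F_4$ be the kernels of the maps $A\to E$ given by
$$z_1,\qquad z_2,\qquad z_1+z_2,\qquad z_1+\sqrt{-d}\,z_2.$$
Up to a common positive factor, their classes are the Hermitian forms
$$|z_1|^2,\qquad |z_2|^2,\qquad |z_1+z_2|^2,\qquad |z_1+\sqrt{-d}\,z_2|^2,$$
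which form a basis of $N(A)$. The same description holds on $A^\sigma$ with $\sigma(\sqrt{-d})$ in place of $\sqrt{-d}$.

Therefore, $[F_j]\mapsto[F_j^\sigma]$ defines an isometry $s\colon N(A)\to N(A^\sigma)$ for the intersection forms. It sends the class of any divisor to the class of its conjugate, so it preserves the positive cones. It preserves the orientations if and only if $\sigma$ fixes $\sqrt{-d}$.
\end{example}

In Sections~\ref{sec:surface} and~\ref{sec:blowup}, $A_1$ and $A_2$ are the surfaces of Example~\ref{ex:cm} for integers $d_1$ and $d_2$, and $\sigma$ satisfies
\begin{equation}\label{eq:sigma}
\sigma(\sqrt{-d_1})=-\sqrt{-d_1},\qquad \sigma(\sqrt{-d_2})=\sqrt{-d_2}.
\end{equation}
For instance, one may take $d_1=2$ and $d_2=1$. We put
$$A=A_1\times A_2,\quad V_r=H^1(A_r),\quad V=V_1\oplus V_2,\quad N_r=N(A_r),$$
and a superscript $\sigma$ marks the corresponding spaces for $A^\sigma$. Let $s_r\colon N_r\to N_r^\sigma$ be the isometries above. For an admissible $\psi\colon N_1\to N_2$, the map $\psi^\sigma=s_2\psi s_1^{-1}$ is admissible, and
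\begin{equation}\label{eq:flip}
\sgn\psi^\sigma=-\sgn\psi.
\end{equation}

\section{Cohomology of conjugate surfaces}\label{sec:surface}

Let $\eta_r\in H^4(A_r)$ be the class of a point, and put
$$\Gamma=\R\eta_1\oplus\R\eta_2\oplus(N_1\otimes N_2)\subset H^4(A)=\textstyle\bigwedge^4V.$$
Let $J_r\in\mathfrak{gl}(V)$ act as the complex structure on $V_r$ and as zero on the other summand. Both $J_1$ and $J_2$, acting as derivations, annihilate $\Gamma$. We say that $\gamma=a\eta_1+b\eta_2+M\in\Gamma\otimes\C$ is \emph{general} if the tensor $M$ has rank $4$ and the annihilator of $\gamma$ in $\mathfrak{gl}(V\otimes\C)$ is spanned by $J_1$ and $J_2$.

\begin{lemma}\label{lem:general}
The general classes form a non-empty Zariski open subset of $\Gamma\otimes\C$. The same holds for $A^\sigma$.
\end{lemma}

\begin{proof}
Openness is clear, so it suffices to find one general class. Choose orthonormal bases $x_1,\ldots,x_6$ of $H^2(A_1;\C)$ and $y_1,\ldots,y_6$ of $H^2(A_2;\C)$ whose first four members span the $(1,1)$-classes. Put
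$$\gamma=\eta_1+\eta_2+M,\qquad M=\sum_{j=1}^6m_j\,x_j\otimes y_j,$$
where $m_5=m_6=0$, and $m_1,\ldots,m_4$ are small non-zero numbers with distinct squares.

The involution $(1,-1)$ of $V_1\oplus V_2$ fixes $\gamma$. Hence the annihilator of $\gamma$ is the sum of its block diagonal part and its off-diagonal part. The map $u\mapsto u\gamma$ is injective on off-diagonal $u$ when $M=0$, and so it remains injective for small $M$.

Let $u=u_1\oplus u_2$ be block diagonal with $u\gamma=0$. The coefficients of $\eta_1$ and $\eta_2$ show that $u_1$ and $u_2$ have trace zero. They therefore act faithfully on $H^2(A_1;\C)$ and $H^2(A_2;\C)$ by skew-symmetric matrices $P$ and $Q$. The equation $uM=0$ gives
$$P_{jk}m_k=m_jQ_{jk},\qquad P_{jk}m_j=m_kQ_{jk}.$$
Thus $P_{jk}=Q_{jk}=0$ whenever $m_j^2\neq m_k^2$. Only $P_{56}$ and $Q_{56}$ remain free, so the annihilator has dimension two. The argument applies to any pair of abelian surfaces.
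\end{proof}

\begin{lemma}\label{lem:divisors}
There are very ample classes $D_1,\ldots,D_8\in N_1\oplus N_2$ such that $\gamma=\sum_{j<k}D_jD_k$ and $\gamma^\sigma=\sum_{j<k}D_j^\sigma D_k^\sigma$ are both general.
\end{lemma}

\begin{proof}
The second elementary symmetric polynomial in eight variables is a non-degenerate quadratic form. Over $\C$ it is a sum of eight squares, and every element of the symmetric square of $(N_1\oplus N_2)\otimes\C\cong\C^8$ is a sum of eight squares. Hence $(D_j)\mapsto\gamma$ maps $((N_1\oplus N_2)\otimes\C)^8$ onto $\Gamma\otimes\C$. The same is true of $(D_j)\mapsto\gamma^\sigma$, defined by means of $s_1\oplus s_2$. By Lemma~\ref{lem:general}, the two conditions define a non-empty Zariski open set. Tuples of very ample classes are Zariski dense, so one of them lies in this set.
\end{proof}

\begin{theorem}[Theorem~\ref{main1}]
Let $D_1,\ldots,D_8$ be as in Lemma~\ref{lem:divisors}, and let $h$ be the hyperplane class of $\CP^6$. Let $S\subset A\times\CP^6$ be a smooth complete intersection of divisors of classes $D_1+h,\ldots,D_8+h$. Then $H^\ast(S)\not\cong H^\ast(S^\sigma)$.
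\end{theorem}

\begin{proof}
The Lefschetz hyperplane theorem gives $H^1(S)=V$, and
$$\int_S\xi=\int_A\xi\gamma\qquad\text{for }\xi\in\textstyle\bigwedge^4V.$$
Write $D_j=D_{1j}+D_{2j}$ with $D_{rj}\in N^+(A_r)$. Then $\gamma=a\eta_1+b\eta_2+M$, where $a,b>0$ and $M=\sum_{j\neq k}D_{1j}\otimes D_{2k}$. Contraction with $M$ is the isomorphism
$$\psi\colon N_1\to N_2,\qquad \psi(x)=\sum_{j\neq k}(x\cdot D_{1j})\,D_{2k}.$$
Both $\psi$ and its adjoint map positive classes to positive classes. Hence both are admissible, and they have the same sign. For $S^\sigma$, the same construction gives $\psi^\sigma$.

Suppose that the two rings are isomorphic. In degree one we obtain $g\colon V\to V^\sigma$ with $\gamma^\sigma=\lambda g(\gamma)$ for some $\lambda\neq0$. Then $g$ carries the annihilator of $\gamma$ to that of $\gamma^\sigma$. The spaces $V_1$ and $V_2$ are exactly the kernels of the non-zero singular elements of $\R J_1+\R J_2$. Therefore $g$ maps $V_1,V_2$ onto $V_1^\sigma,V_2^\sigma$ in some order. Let $g_1,g_2$ be its restrictions.

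Since $M$ has rank $4$, each $g_r$ maps $N_r$ onto the $(1,1)$-classes of its target. By Lemma~\ref{lem:orientation}, $\det g_r>0$, and comparing the coefficients of the point classes gives $\lambda>0$. Comparing the mixed components gives
$$\psi'g_1=\lambda(\det g_1)\,g_2\psi.$$
Here $\psi'$ is $\psi^\sigma$ if $g$ preserves the order of the factors, and it is the adjoint of $\psi^\sigma$ otherwise. Lemma~\ref{lem:sign} now gives $\sgn\psi=\sgn\psi^\sigma$, which contradicts \eqref{eq:flip}.
\end{proof}

\section{Square-zero classes of simply connected threefolds}\label{sec:three}

Let $\alpha$ be a root of $t^3+t^2-2t-1$. It is a unit, and $\Q(\alpha)$ is the totally real cyclic cubic subfield of the seventh cyclotomic field. Number its three real conjugates so that
$$\alpha_1^2<\alpha_2^2<\alpha_3^2.$$
The field $K=\Q(\alpha,i)$ is a CM field with Galois group $\Z/3\times\Z/2$.

Let $B$ be an abelian threefold with an action of $\Z[\alpha,i]$, and denote the action of $i$ by $\iota$. There are linear coordinates $z_1,z_2,z_3$ on $B$ such that $\alpha$ multiplies $z_j$ by $\alpha_j$ and $\iota$ multiplies it by $\epsilon_ji$, where $\epsilon_j=\pm1$. We call $(\epsilon_1,\epsilon_2,\epsilon_3)$ the \emph{type} of $B$. Every type occurs, by the theory of complex multiplication \cite{Shimura}. We assume that exactly one $\epsilon_j$ is negative.

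Put $u_j=dz_j$ if $\epsilon_j=1$, and $u_j=d\bar z_j$ if $\epsilon_j=-1$. Then $\iota^\ast u_j=iu_j$. The space $P$ of $\iota$-invariant classes in $H^2(B)$ consists of the classes
$$y=\frac i2\sum_{j,k}y_{jk}\,u_j\wedge\bar u_k$$
with $(y_{jk})$ Hermitian, and $\int_By^3$ is a fixed non-zero multiple of $\det(y_{jk})$. By the \emph{rank} of $y$ we mean the rank of this matrix.

\begin{lemma}\label{lem:curve}
For every curve $C\subset B$, there are $c_1,c_2,c_3>0$ such that
$$\int_Cy=\sum_j\epsilon_jc_jy_{jj},\qquad \int_{\alpha(C)}y=\sum_j\epsilon_j\alpha_j^2c_jy_{jj}\qquad\text{for all }y\in P.$$
\end{lemma}

\begin{proof}
The classes $u_j,\bar u_j$ span the six eigenlines of $K$ in $H^1(B;\C)$. Integration over $C$ is defined over $\Q$. Hence the set of pairs of eigenlines on whose product it is non-zero is stable under the Galois group.

The six pairs $\{u_j,\bar u_k\}$ with $j\neq k$ form one orbit. One of the products $u_j\wedge\bar u_k$ has type $(2,0)$, since the $\epsilon_j$ are not all equal. Thus all six integrals vanish. The three pairs $\{u_j,\bar u_j\}$ also form one orbit, and the numbers $c_j=\int_C\frac i2dz_j\wedge d\bar z_j$ are non-negative and not all zero. Hence they are all positive. The second formula follows from $\alpha^\ast u_j=\alpha_ju_j$.
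\end{proof}

The quotient $Q=B/\langle\iota\rangle$ is a projective threefold with isolated quotient singularities, since $\iota^2=-1$. The automorphism $\alpha$ descends to $Q$. Let $C_1$ and $C'_1$ be general complete intersection curves of a very ample linear system on $Q$, and put $C_2=\alpha(C'_1)$. Then $C_1$ and $C_2$ are disjoint smooth curves in the smooth locus. Let $X$ be obtained from $Q$ by taking a projective resolution of the singular points and blowing up $C_1$ and $C_2$.

\begin{lemma}\label{lem:pi1}
The threefold $X$ is simply connected.
\end{lemma}

\begin{proof}
We have $Q=\C^3/G$, where $G$ is generated by the affine maps $z\mapsto\iota z+v$ with $v$ in the lattice of $B$. Each of these maps has a fixed point. By Armstrong's theorem \cite{Arm}, $\pi_1(Q)$ is the quotient of $G$ by the subgroup generated by the elements with fixed points, so it is trivial. Resolving quotient singularities does not change the fundamental group \cite[Theorem~7.8]{Kol}, and neither does blowing up a smooth curve.
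\end{proof}

Let $e_1,e_2$ be the classes of the exceptional $\CP^1$-bundles over $C_1,C_2$. Let $W$ be the span of the exceptional divisors over the singular points. Then
$$H^2(X)=P\oplus\R e_1\oplus\R e_2\oplus W.$$
The space $W$ annihilates the other summands, $e_1e_2=0$, and
\begin{equation}\label{eq:products}
yy'e_k=0,\qquad ye_k^2=-y\cdot C_k\qquad\text{for }y,y'\in P.
\end{equation}
The next proposition shows, in the manner of \cite{CP}, that the zero-divisors of the simplest kind come from the base.

\begin{proposition}\label{prop:squarezero}
There is a class $x\in H^2(X)$ with
\begin{equation}\label{eq:invariant}
x^2=0\qquad\text{and}\qquad\dim\bigl(x\cdot H^2(X)\bigr)=4
\end{equation}
if and only if $B$ has type $(1,-1,1)$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, $\dim(x\cdot H^2(X))$ is the rank of the symmetric form $q_x(x',x'')=xx'x''$. Suppose that $x=y+t_1e_1+t_2e_2+w$ satisfies \eqref{eq:invariant}.

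Let $H$ be an ample class with $W$-component $w'$. Then $0=x^2w'=w^2w'=w^2H$. On a general hyperplane section, the divisors spanning $W$ cut out contracted curves, whose intersection form is negative definite. Hence $w=0$.

For an ample class $y'$ of $Q$, \eqref{eq:products} gives
\begin{equation}\label{eq:ample}
0=x^2y'=y^2y'-t_1^2(y'\cdot C_1)-t_2^2(y'\cdot C_2).
\end{equation}
Thus $y\neq0$, for otherwise $x=0$. The restriction of $q_x$ to $P$ is a non-zero multiple of the Hessian of the determinant at $y$. Diagonalizing $y$, one finds that this Hessian has rank $4$, $6$ or $9$ when $y$ has rank $1$, $2$ or $3$, respectively. So $y$ has rank one and $y^2=0$. Then \eqref{eq:ample} gives $t_1=t_2=0$.

Conversely, any $y\in P$ of rank one satisfies $y^2=0$. By \eqref{eq:products}, the rank of $q_y$ is $4$ plus the number of $k$ with $y\cdot C_k\neq0$. Therefore \eqref{eq:invariant} has a solution if and only if some $y$ of rank one is orthogonal to both $C_1$ and $C_2$.

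Such a $y$ has the form $\pm(\zeta_j\bar\zeta_k)$ with $0\neq\zeta\in\C^3$. By Lemma~\ref{lem:curve}, the two conditions are
$$\sum_j\epsilon_jc_j|\zeta_j|^2=0,\qquad\sum_j\epsilon_j\alpha_j^2c_j|\zeta_j|^2=0.$$
Let $k$ be the index with $\epsilon_k=-1$. These equations have a non-zero solution exactly when $\alpha_k^2$ is a convex combination of the other two squares, that is, when $k=2$.
\end{proof}

\begin{theorem}[Theorem~\ref{main2}]
Let $B$ have type $(1,-1,1)$, and let $\sigma$ satisfy $\sigma(i)=i$ and $\sigma(\alpha_2)\neq\alpha_2$. Then $X$ and $X^\sigma$ are simply connected, and $H^\ast(X)\not\cong H^\ast(X^\sigma)$.
\end{theorem}

\begin{proof}
The threefold $X^\sigma$ is obtained from $B^\sigma$ by the same construction, so Lemma~\ref{lem:pi1} applies to both. On the tangent space of $B^\sigma$, the eigenvalue $-i$ of $\iota^\sigma$ occurs together with the eigenvalue $\sigma(\alpha_2)$ of $\alpha^\sigma$. Hence $B^\sigma$ has type $(-1,1,1)$ or $(1,1,-1)$. By Proposition~\ref{prop:squarezero}, \eqref{eq:invariant} has a solution on $X$ and has none on $X^\sigma$.
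\end{proof}

\section{Cohomology of blow-ups along surfaces}\label{sec:blowup}

In this section we store the sign of Section~\ref{sec:sign} in a projective bundle over a surface, which we place in a given variety as an exceptional divisor. We first describe the part of the ring that will be used.

\begin{definition}
A \emph{system} is a pair $(H,\cF)$, where $H$ is a finite dimensional real vector space and $\cF$ is a linear space of alternating forms on $H$. The direct sum of two systems is $(H\oplus H',\cF\oplus\cF')$, the forms being extended by zero. A system is \emph{reduced} if no non-zero vector lies in the radical of all its forms.
\end{definition}

For an $n$-dimensional variety $Y$ with $n\geq4$, let $\cS(Y)$ be the system on $H^3(Y)$ spanned by the forms
$$(u,v)\longmapsto\int_Yuv\,x_1\cdots x_{n-3},\qquad x_1,\ldots,x_{n-3}\in H^2(Y).$$
Its isomorphism class depends only on the graded ring $H^\ast(Y)$. The following cancellation lemma uses the idea of Harrison's unique decomposition of forms of higher degree \cite{Har}.

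\begin{lemma}\label{lem:cancel}
Let $\cS_1$ and $\cS_2$ be reduced systems. If $\cS\oplus\cS_1\cong\cS\oplus\cS_2$ for some system $\cS$, then $\cS_1\cong\cS_2$.
\end{lemma}

\begin{proof}
After dividing by the common radical, we may assume that $\cS$ is reduced. Direct summands of a reduced system $(H,\cF)$ correspond to the idempotents $p$ of $H$ such that, for all $\omega\in\cF$,
$$\omega_p(u,v):=\omega(pu,v)=\omega(u,pv)\qquad\text{and}\qquad\omega_p\in\cF.$$
For two such idempotents $p$ and $p'$,
$$\omega(pp'u,v)=\omega_p(p'u,v)=\omega_p(u,p'v)=\omega(pu,p'v)=\omega(p'pu,v).$$
Hence $pp'=p'p$. These idempotents thus form a finite Boolean algebra, whose atoms give the unique decomposition into indecomposable systems. Counting the summands of each isomorphism type proves the lemma.
\end{proof}

We return to $A=A_1\times A_2$. Choose very ample classes $h_r\in N_r$, and a linear isomorphism $\phi\colon N_1\to N_2$, defined over $\Q$, such that
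$$\phi(h_1)=h_2,\qquad\phi(h_1^\perp)=h_2^\perp.$$
By rescaling $\phi$ on $h_1^\perp$ if necessary, we may assume that the quadratic forms $x^2$ and $\phi(x)^2$ on $N_1$ are not proportional.

Let $U\subset N_1\oplus N_2$ be the graph of $\phi$. It is a rational subspace containing an ample class, so it has a basis of very ample classes $L_1=h_1+h_2,\,L_2,\,L_3,\,L_4$. Let $T\subset A$ be a smooth complete intersection of two divisors of class $L_1$. Then $H^1(T)=V$. Let $\cS_T$ be the system on $V$ consisting of the forms
$$(a,a')\longmapsto\int_Taa'x,\qquad x\in U.$$
It is reduced because $U$ contains an ample class. Define $\cS_{T^\sigma}$ in the same way from the conjugate data.

\begin{lemma}\label{lem:model}
The systems $\cS_T$ and $\cS_{T^\sigma}$ are not isomorphic.
\end{lemma}

\begin{proof}
Identify $x\in N_r$ with the form $(a,a')\mapsto\int_{A_r}aa'x$ on $V_r$. Let $x=th_1+x_0$ with $x_0\in h_1^\perp$. Expanding $(x+\phi(x))(h_1+h_2)^2$, we see that the form defined by $x+\phi(x)$ is block diagonal, with blocks
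$$(h_2^2)\,(3th_1+x_0)\in N_1\qquad\text{and}\qquad(h_1^2)\,\phi(3th_1+x_0)\in N_2.$$
Thus the space of forms of $\cS_T$ is the graph of $\psi=(h_1^2/h_2^2)\,\phi$. This map is admissible, since $\psi(h_1)$ is positive and $\psi(x)\cdot h_2$ has the same sign as $x\cdot h_1$. Likewise, $\cS_{T^\sigma}$ is given by the graph of $\psi^\sigma$.

Over $\C$, the degenerate members of the graph form two distinct irreducible quadric cones, $x^2=0$ and $\psi(x)^2=0$. A general point of the first cone has $x=u\wedge v$ with $u\in H^{1,0}(A_1)$ and $v\in H^{0,1}(A_1)$, and the radical of the corresponding form is spanned by $u$ and $v$. These radicals span $V_1\otimes\C$. Similarly, the second cone determines $V_2\otimes\C$.

An isomorphism of the two systems therefore maps $V_1,V_2$ onto $V_1^\sigma,V_2^\sigma$ in some order. Let $g_1,g_2$ be its restrictions. The form of $g_r(x)$ pulls back to $\det g_r$ times the form of $x$. Hence each $g_r$ maps $N_r$ onto the $(1,1)$-classes of its target, and
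$$\psi'g_1=\frac{\det g_1}{\det g_2}\,g_2\psi,$$
where $\psi'$ is $\psi^\sigma$ or its inverse. Lemmas~\ref{lem:orientation} and~\ref{lem:sign} give $\sgn\psi=\sgn\psi^\sigma$, contrary to \eqref{eq:flip}.
\end{proof}

Now let $X$ be a variety of dimension $n\geq4$, and put $L_k=L_1$ for $4<k\leq n$. Let $X'$ be the blow-up of $X$ at four points, with exceptional classes $f_1,\ldots,f_4$. For a sufficiently ample class $G$ on $X$, the classes
$$G_k=G-\sum_{j=1}^4(1+\delta_{jk})f_j,\qquad k=1,\ldots,n,$$
are very ample on $X'$. Let $\Sigma\subset T\times X'$ be a general complete intersection of divisors of classes $L_k+G_k$, $k=1,\ldots,n$. It is a smooth surface, and the Lefschetz hyperplane theorem gives $H^1(\Sigma)=V\oplus H^1(X)$.

\begin{lemma}\label{lem:immersion}
The projection $\Sigma\to X'$ is an embedding if $n\geq5$. If $n=4$, it is an immersion which identifies only finitely many pairs of points, and the two tangent planes at each such pair are transversal.
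\end{lemma}

\begin{proof}
A subscheme of length two imposes two conditions on each of the $n$ very ample linear systems. The non-reduced subschemes of length two lying in a slice $T\times\{x\}$ form a family of dimension $n+3<2n$. So $\Sigma$ contains none of them, and the projection is an immersion.

The triples $(t,t',x)$ with $t\neq t'$ form a smooth space of dimension $n+4$. On it, the conditions $(t,x),(t',x)\in\Sigma$ define the zero scheme of a general section of a globally generated bundle of rank $2n$. This scheme is $\Sigma\times_{X'}\Sigma$ minus the diagonal. It is empty for $n\geq5$. For $n=4$ it is finite and reduced, which is the asserted transversality.
\end{proof}

Let $X''$ be the blow-up of $X'$ at the multiple points of the image of $\Sigma$, if there are any. The strict transform $\widetilde\Sigma\subset X''$ is a smooth surface, obtained from $\Sigma$ by blowing up points. Let $Y$ be the blow-up of $X''$ along $\widetilde\Sigma$.

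\begin{proposition}\label{prop:split}
We have $\cS(Y)\cong\cS'\oplus\cS_T$, where $\cS'$ is a system on $H^3(X)\oplus H^1(X)$. The system $\cS'$ depends only on $X'$, the classes $G_k$, and the intersection numbers $L_k\cdot L_l$ on $T$.
\end{proposition}

\begin{proof}
The exceptional divisor of $Y\to X''$ is the $\CP^{n-3}$-bundle associated with the normal bundle $\nu$ of $\widetilde\Sigma$. Let $e$ be its class. Then
$$H^2(Y)=H^2(X'')\oplus\R e,\qquad H^3(Y)=H^3(X)\oplus jH^1(\Sigma),$$
where $j$ is the pull-back to the exceptional divisor followed by the Gysin map.

Let $m$ be a monomial of length $n-3$ in $e$ and classes $y\in H^2(X'')$. Let $\beta,\beta'\in H^3(X)$ and $a,a'\in H^1(\Sigma)$. Integration along the fibers of the projective bundle gives the following formulas, in which the signs depend only on $n$:
\begin{align*}
\int_Y\beta\beta'm&=\int_{X''}\beta\beta'm&&\text{if $e$ does not occur in }m,\\
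\int_Y\beta\,j(a)\,m&=\pm\int_{\widetilde\Sigma}\beta a&&\text{if }m=e^{n-3},\\
\int_Yj(a)j(a')\,m&=\pm\int_{\widetilde\Sigma}aa'y&&\text{if }m=e^{n-4}y,\\
\int_Yj(a)j(a')\,m&=\pm\int_{\widetilde\Sigma}aa'c_1(\nu)&&\text{if }m=e^{n-3}.
\end{align*}
In all other cases these integrals vanish.

The exceptional classes of $X''\to X'$ and of $\widetilde\Sigma\to\Sigma$ contribute nothing to these formulas. Modulo the latter, adjunction gives
$$c_1(\nu)=2L_1+\sum_k(L_k+G_k).$$
Thus every integral over $\widetilde\Sigma$ above is an integral over $T\times X'$ against $\prod_k(L_k+G_k)$. We draw three conclusions.

First, $jV$ is orthogonal to $H^3(X)\oplus jH^1(X)$ for every form of $\cS(Y)$, because the relevant integrands have odd degree on $T$. The restrictions of the forms to $H^3(X)\oplus jH^1(X)$ make up a system $\cS'$, which involves only the data listed in the statement.

Second, the restriction of every form to $jV$ belongs to $\cS_T$. Indeed, for $a,a'\in V$, $x\in U$ and $y\in H^2(X')$, we have
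$$\int_\Sigma aa'x=(G_1\cdots G_n)\int_Taa'x,\qquad
\int_\Sigma aa'y=\sum_k\Bigl(y\prod_{l\neq k}G_l\Bigr)\int_Taa'L_k.$$

Third, consider $m=e^{n-4}f_i$ for $i=1,\ldots,4$. Since $f_i$ annihilates $H^1(X)$ and $H^3(X)$, the corresponding form vanishes on $H^3(X)\oplus jH^1(X)$. Since $f_i\prod_{l\neq k}G_l=2-\delta_{ik}$, its restriction to $jV$ is, up to sign, the form of the class
$$2(L_1+\cdots+L_n)-L_i.$$
With respect to the basis $L_1,\ldots,L_4$, these four classes have determinant $1-2n\neq0$, so they span $U$. Hence every form of $\cS_T$, extended by zero, belongs to $\cS(Y)$.

Together, these statements give $\cS(Y)=\cS'\oplus\cS_T$.
\end{proof}

\begin{theorem}[Theorem~\ref{main3}]
For every variety $X$ of dimension $n\geq4$, one can choose $d_1$, $d_2$ and $\sigma$ so that $Y$ and $Y^\sigma$ are both birational to $X$ and $H^\ast(Y)\not\cong H^\ast(Y^\sigma)$.
\end{theorem}

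\begin{proof}
The variety $X$, the four points and a divisor of class $G$ are defined over a finitely generated field $k_0\subset\C$. Put $d_2=1$. The field $k_0(i)$ contains only finitely many quadratic number fields, so we can choose $d_1$ with $\sqrt{-d_1}\notin k_0(i)$. Then there is $\sigma\in\Aut(\C)$ which fixes $k_0$ pointwise and satisfies \eqref{eq:sigma}.

Since $\sigma$ fixes $k_0$, the variety $Y^\sigma$ is obtained by the same construction from the same $X'$ and $G_k$, with $T^\sigma$ in place of $T$. In particular, it is birational to $X$. Conjugation preserves the numbers $L_k\cdot L_l$, so Proposition~\ref{prop:split} gives
$$\cS(Y)\cong\cS'\oplus\cS_T,\qquad\cS(Y^\sigma)\cong\cS'\oplus\cS_{T^\sigma}$$
with the same $\cS'$. By Lemmas~\ref{lem:cancel} and~\ref{lem:model}, these two systems are not isomorphic. Hence neither are the rings.
\end{proof}

\section{Topology of conjugate varieties of lower dimension}

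It remains to see that the dimensions in our theorems are optimal. The next proposition is a standard consequence of known classification results, and we include it for completeness.

\begin{proposition}\label{prop:low}
Let $X$ be a variety and let $\sigma\in\Aut(\C)$. Then $X$ and $X^\sigma$ are homeomorphic in each of the following cases:
\begin{enumerate}
\item $X$ is a curve;
\item $X$ and $X^\sigma$ are simply connected surfaces;
\item $X$ is a rational threefold.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), the genus is preserved.

In case (2), the rank and the signature of the intersection form are determined by the Chern numbers. The form is even if and only if the canonical bundle is a square in the Picard group. All three invariants are preserved by conjugation. They determine the form when it is indefinite, and also when it is definite by Donaldson's theorem \cite{Don}. Freedman's theorem \cite{Fre} then gives a homeomorphism.

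In case (3), both threefolds are rational. Hence they are simply connected, their integral cohomology is torsion free \cite{AM}, and $H^2(-;\Z)$ is the Picard group. Conjugation of line bundles is therefore an isomorphism of the groups $H^2(-;\Z)$. It preserves the cubic form, the class $c_1$, and the linear form $c_2$. So it also preserves $w_2\equiv c_1\pmod 2$ and $p_1=c_1^2-2c_2$. The third Betti numbers agree as well. By Wall \cite{Wall} and Jupp \cite{Jupp}, these data determine a closed simply connected smooth $6$-manifold with torsion free cohomology up to diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main4}]
The required pairs exist by Theorems~\ref{main1}, \ref{main2} and~\ref{main3}. For simply connected examples with $n\geq4$, take $X=\CP^n$ in Theorem~\ref{main3}. The three ``only if'' statements follow from Proposition~\ref{prop:low}, applied to rational varieties in the last case.
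\end{proof}

\end{document}
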